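\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\def\pf{\noindent{\bf Proof. }}
\def\qed{\hfill$\Box$\medskip}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\ep{\varepsilon}
\def\dv{{\rm div}}

\title{\bf Image localization for positive cycles and the exactness of negative definite symplectic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lee and Parker confine the holomorphic curves of a K\"ahler surface to a canonical divisor by means of a closed 2-form that is nonnegative on complex lines. We study closed positive currents in a symplectic 4-manifold with convex boundary, where a similar localization holds, and prove that every minimal strong filling with $b^+=0$ deforms to a Liouville domain, uniquely up to Liouville homotopy. Consequently weak, strong and Liouville fillability are equivalent on every Heegaard Floer L-space. The neighborhood of a spin curve shows that the theorem fails when $b^+=1$.
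\end{abstract}
\bigskip

A compact symplectic 4-manifold $(W,\omega)$ can bound a contact 3-manifold $(Y,\xi)$ in several senses. It is a {\em weak filling} if $\omega$ is positive on $\xi$. It is a {\em strong filling} if, near $Y$, $\omega$ has a primitive that restricts to a contact form for $\xi$. It is a {\em Liouville} (or exact) {\em filling} if such a primitive exists on all of $W$, and the primitive is then called a Liouville form. These notions differ. Eliashberg \cite{E} found contact structures that are weakly but not strongly fillable. Ghiggini \cite{G} found strongly fillable ones with no Stein filling, and his argument excludes Liouville fillings too (see \cite{Bo}, and \cite{Mi} for more examples).

Call a filling {\em minimal} if it contains no symplectic sphere of self-intersection $-1$. For many contact manifolds, every minimal filling is known to deform to an exact one. The broadest results are those of Wendl \cite{W1} and Niederkr\"uger--Wendl \cite{NW} for planar contact structures, and their extension to spinal open books with a planar page \cite{LVW}. These prove more, since they give Stein structures, but they depend on foliating the filling by holomorphic curves of genus zero. Fillings of planar contact structures have $b^+=0$ \cite{Et}, and so do all fillings of L-spaces \cite{OS}, whether planar or not. This raises a question which, as far as we know, has been open: {\em does $b^+=0$ alone force a minimal strong filling to be exact up to deformation? In particular, is every fillable contact structure on an L-space Liouville fillable?}

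We answer both parts affirmatively. One step of the proof has an analogue in Gromov--Witten theory. Given a holomorphic 2-form $\alpha$ on a K\"ahler surface, Lee \cite{L} defined an almost complex structure $J_\alpha$ whose curves of type $(1,1)$ all lie in the divisor of $\alpha$. Lee and Parker \cite{LP1,LP2} then perturbed $J_\alpha$ and studied the curves that remain. Their localization uses only that ${\rm Re}\,\alpha$ is closed and is nonnegative on complex lines. It therefore holds for any such form, and for all {\em positive cycles}, that is, closed currents built from complex lines:

\medskip
\noindent{\bf Image Localization Property:} {\em If a closed 2-form is nonnegative on complex lines and has period zero on a positive cycle, then the cycle lies in the set where the form fails to be strictly positive.}
\medskip

\noindent A filling has two such forms. One is an exact form supported near $Y$, and it keeps positive cycles away from the boundary. The other is $\omega$, which in a strong filling has period zero on the radical of the intersection form. When $b^+=0$ it follows that every nonzero positive cycle has negative self-intersection. On the other hand, a generic perturbation of $J$ then removes all closed holomorphic curves from a minimal filling, and we prove:

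\medskip
\noindent{\bf Positivity Property:} {\em If there are no closed holomorphic curves, every positive cycle has nonnegative self-intersection.}
\medskip

\noindent Thus a generic $J$ has no positive cycles at all, and by duality it is tamed by an exact form.

\bigskip
\noindent{\bf Main Theorem.} {\em Let $W$ be a compact oriented 4-manifold with $b^+(W)=0$ and contact boundary $(Y,\xi)$.
\begin{enumerate}
\item[(a)] Let $\omega$ be a minimal weak filling with $[\omega|_Y]=0$ in $H^2(Y;\R)$, for example a minimal strong filling. Then there is a Liouville form $\lambda$ such that $(1-s)\omega+s\,d\lambda$ is a weak filling for all $s\in[0,1]$. If $\omega$ is a strong filling, so are all of these forms.
\item[(b)] If $\lambda_0,\lambda_1$ are Liouville forms and $d\lambda_0,d\lambda_1$ are joined by a path of weak fillings $\omega_t$ with $[\omega_t|_Y]=0$, then $\lambda_0$ and $\lambda_1$ are joined by a path of Liouville forms.
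\end{enumerate}}

\noindent{\bf Corollary.} {\em A contact structure on an L-space is Liouville fillable if and only if it is weakly fillable, and each of its minimal weak fillings deforms to a Liouville filling.}
\bigskip

The Corollary applies, for instance, to the link of every rational surface singularity \cite{N}. The canonical contact structure on such a link is planar only when the fundamental cycle is reduced \cite{GGP}. We do not claim that the fillings obtained are Stein. For L-spaces that stronger statement is not decided here.

The work lies in the Positivity Property. In the integrable case it follows from Siu's theorem \cite{Siu} and regularization by local potentials, but our $J$ is generic and local potentials are not available. There are two issues: (i) estimating the self-intersection of a current, and (ii) showing that the part of the current that spoils the estimate is a closed curve. Sections~1 and~2 contain the localization and transversality arguments. Section~3 treats (i) with the heat kernel, and Section~4 uses the same estimate to treat (ii). The Main Theorem is proved in Section~5. In Section~6, the spin curves of Lee and Parker show that the hypothesis $b^+=0$ is sharp.

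Several ideas are borrowed. The duality between cycles and forms is Sullivan's \cite{Su} (see also \cite{HL}). Combining it with Siu's theorem and the sign of the intersection form is the strategy behind the Nakai criterion of Buchdahl \cite{Bu} and Lamari \cite{La}. Section~4 imitates the renormalization argument of DiPerna and Lions \cite{DL}. For complex fillings, Bogomolov and de Oliveira \cite{BO} removed curves by deforming the complex structure. Positive currents on almost complex manifolds are studied in \cite{El,TWZZ}, and taming forms on closed 4-manifolds in the recent preprint \cite{O}. We use none of these three papers. Sections~3 and~4 are included as tools, with no claim of priority.

\section{Positive cycles in a filling}

Orient $Y=\partial W$ as the boundary; it may be disconnected. Write $\xi=\ker\theta$ with $\theta\wedge d\theta>0$, and orient $\xi$ by $d\theta$. A {\em contact form for $\xi$} means a positive multiple of $\theta$. Symplectic forms are assumed to induce the orientation of $W$.

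Let $\omega$ be a weak filling. An almost complex structure $J$ is {\em adapted} if it is tamed by $\omega$ and $J\xi=\xi$ along $Y$. Adapted structures exist, also in families, because $TW|_Y=\xi\oplus\xi^\omega$ and the tame structures at each point form a contractible space.

Choose a metric for which $J$ is orthogonal, and let $\P\to W$ be the bundle of complex lines. We identify a line $\ell$ with its unit bivector $e\wedge Je$, so that each 2-form $\phi$ is a function on $\P$. The inequalities $\phi>0$ and $\phi\ge0$ refer to this function. A closed form with $\phi>0$ is symplectic and tames $J$.

\begin{defn}
A {\em positive cycle} is a current $T(\phi)=\int_\P\phi(\ell)\,d\nu(\ell)$, where $\nu$ is a finite nonnegative Borel measure on $\P$, such that $T(d\gamma)=0$ for every smooth 1-form $\gamma$ on $W$.
\end{defn}

This notion does not depend on the metric. A positive cycle has a class $[T]\in H_2(W;\R)$, with self-intersection $[T]^2$. Every closed $J$-holomorphic curve is a positive cycle. (Curves are always nonconstant.) The next lemma is \cite[Lemma~1.1]{LP2} with cycles in place of curves.

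\begin{lemma}[Image Localization]\label{IL}
Let $\beta\ge0$ be a closed 2-form and $T$ a positive cycle with $\langle[\beta],[T]\rangle=0$. Then $T$ is supported in the set of points at which $\beta$ vanishes on some complex line.
\end{lemma}

\pf The continuous function $\beta\ge0$ on $\P$ has integral zero, so it vanishes on the support of $\nu$. \qed

We first apply this near the boundary. Write $d^cu=-du\circ J$.

\begin{lemma}\label{core}
For adapted $J$ there are a compact set $W_0\subset{\rm int}\,W$ and a 1-form $\lambda_J$ such that $\lambda_J|_Y$ is a contact form for $\xi$, $d\lambda_J\ge0$ everywhere, and $d\lambda_J>0$ over $W\setminus W_0$. Hence every positive cycle is supported in $W_0$. The same $W_0$ serves for all adapted structures $C^1$-close to $J$, or to a member of a given compact family.
\end{lemma}

\pf Let $\rho\le0$ be a defining function for $Y$. The form $d\rho\wedge d^c\rho$ takes the value $d\rho(e)^2+d\rho(Je)^2$ on $e\wedge Je$. So it is nonnegative, and along $Y$ it vanishes only on the line $\xi$. It follows that $d\rho\wedge d^c\rho\wedge\omega>0$ along $Y$. Since $\theta\wedge\omega>0$ on $Y$ as well, $d^c\rho|_Y$ is a positive multiple of $\theta$. In particular $dd^c\rho$ is positive on $\xi$.

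Put $u=e^{C\rho}-1$. For large $C$,
$$dd^cu=Ce^{C\rho}\,(dd^c\rho+C\,d\rho\wedge d^c\rho)$$
is positive along $Y$, and hence on a collar $\{-2\ep\le u\le0\}$. Choose a smooth function $h$ with $h=0$ on $(-\infty,-\ep]$ and $h',h''>0$ on $(-\ep,\infty)$. Set $\lambda_J=h'(u)\,d^cu$ and $W_0=\{u\le-\ep\}$. Then
$$d\lambda_J=h'(u)\,dd^cu+h''(u)\,du\wedge d^cu$$
has the stated signs, and Lemma~\ref{IL} applies to it. Positivity of $dd^cu$ on the collar is $C^1$-open in $J$, and $C$ and $\ep$ can be chosen uniformly over a compact family. \qed

The second application is to $\omega$ itself.

\begin{lemma}\label{neg}
If $b^+(W)=0$ and $[\omega|_Y]=0$, then every nonzero positive cycle has $[T]^2<0$.
\end{lemma}

\pf The intersection form on $H_2(W;\R)$ is negative semidefinite. If $[T]^2\ge0$, then $[T]$ lies in its radical. By Poincar\'e duality and the exact sequence of $(W,Y)$, the radical is the image of $H_2(Y;\R)$. Hence $\langle[\omega],[T]\rangle=0$. Since $\omega>0$, Lemma~\ref{IL} gives $T=0$. \qed

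Positive cycles are the only obstruction to exactness:

\begin{lemma}\label{dual}
If an adapted $J$ has no nonzero positive cycle, there is a Liouville form $\lambda$ with $d\lambda>0$.
\end{lemma}

\pf Suppose the subspace of exact forms in $C(\P)$ misses the open cone of positive functions. The Hahn--Banach theorem then gives a nonzero functional that vanishes on the subspace and is nonnegative on the cone. This is a measure $\nu$ defining a nonzero positive cycle, contrary to assumption. So $d\gamma>0$ for some 1-form $\gamma$.

Let $\chi$ be a cutoff function equal to 1 on an open neighborhood $O$ of $W_0$ and to 0 near $Y$. Set $\lambda=\chi\gamma+C\lambda_J$. Over $O$ we have $d\lambda\ge d\gamma>0$. Over the compact set $W\setminus O$ we have $d\lambda_J>0$, so $d\lambda>0$ there for large $C$. Finally, $\lambda|_Y=C\lambda_J|_Y$ is a contact form for $\xi$. \qed

\section{Closed curves for generic $J$}

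We use two standard facts about a simple closed connected $J$-holomorphic curve of genus $g$ in a class $A$ (see \cite[Chapter~2]{W2}). The first is the adjunction formula
\begin{equation}\label{adj}
A^2=c_1(A)+2g-2+2\delta ,
\end{equation}
where $\delta\ge0$, with equality exactly for embedded curves. The second is transversality. Fix an open set $O$. For generic perturbations of $J$ supported in $O$, the simple curves in $O$ form a manifold of dimension
\begin{equation}\label{ind}
{\rm ind}=2\,(g-1+c_1(A)).
\end{equation}
For a generic perturbation of a path $J_t$ with fixed endpoints, the simple curves in $O$ with $0<t<1$ form a manifold of dimension ${\rm ind}+1$. The perturbations can be taken arbitrarily $C^\infty$-small.

We take $O$ to be a neighborhood of $W_0$ with closure in the interior of $W$. Small perturbations are then still adapted, and by Lemma~\ref{core} all of their closed curves lie in $O$. The word ``generic'' will refer to these perturbations.

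\begin{lemma}\label{generic}
For generic $J$, and for each interior member of a generic path, a simple closed curve either has $A^2\ge0$ or is an embedded sphere with $A^2=-1$ and $c_1(A)=1$.
\end{lemma}

\pf In both cases ${\rm ind}\ge-1$. The index is even, so $c_1(A)\ge1-g$. Then (\ref{adj}) gives $A^2\ge g-1+2\delta$. If $A^2<0$, we must have $g=\delta=0$, $A^2=-1$ and $c_1(A)=1$. \qed

\section{Estimates on the self-intersection}

Fix an adapted $J$ and a positive cycle $T$ with measure $\nu$. Let $\mu$ be the projection of $\nu$ to $W$; it is supported in $W_0$. Extend the metric to a closed oriented 4-manifold $X\supset W$, such as the double. The number $[T]^2$ is the same in $X$ as in $W$. We use $J$ only near $W_0$.

Embed $X$ isometrically in $\R^n$. Balls $B_r(x)$ and the distance $|x-y|$ are Euclidean. Lines $\ell,\ell'\in\P$ have base points $x,y$ respectively, and $|\ell-\ell'|$ is measured in $\Lambda^2\R^n$. Let $Q_\ell$ denote orthogonal projection of $\R^n$ onto $\ell^\perp$. Constants may depend on $T$, $J$ and the embedding, but not on the scale.

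\subsection{The density}

\begin{lemma}\label{var}
There is a bounded continuous map $H:\P\to\R^n$ with $H(\ell)\perp\ell$ such that, for every smooth vector field $V$ on $\R^n$,
\begin{equation}\label{fv}
\int\dv_\ell V\,d\nu=\int\langle V,H(\ell)\rangle\,d\nu .
\end{equation}
\end{lemma}

\pf If $V$ is tangent to $X$, take $\gamma=\langle JV,\cdot\,\rangle$. For $\ell=e\wedge Je$,
$$d\gamma(\ell)=\dv_\ell V-\big\langle V,\ (\nabla_eJ)Je-(\nabla_{Je}J)e\big\rangle .$$
Each $\nabla_vJ$ is skew and anticommutes with $J$, so it maps $\ell$ into $\ell^\perp$. Since $T(d\gamma)=0$, this proves (\ref{fv}) for tangent fields. If $V$ is normal to $X$, then $\dv_\ell V=-\langle V,{\rm II}(e,e)+{\rm II}(Je,Je)\rangle$. This adds to $H$ a vector normal to $X$. \qed

Thus $\nu$ is a 2-varifold with bounded mean curvature. Let $\Lambda=\sup|H|$, and set $\sigma(x,\ell')=|Q_{\ell'}(y-x)|/|y-x|$. Allard's monotonicity formula \cite[\S17, \S40]{Si} states that, for $0<s<r$,
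\begin{equation}\label{mono}
e^{\Lambda r}\,\frac{\mu(B_r(x))}{r^2}-e^{\Lambda s}\,\frac{\mu(B_s(x))}{s^2}\ \ge\ \int_{B_r(x)\setminus B_s(x)}\frac{\sigma^2}{|y-x|^2}\,d\nu(\ell').
\end{equation}
Hence $\mu(B_r(x))\le Cr^2$ for all $x$ and $r$, and the bounded density
$$\Theta(x)=\lim_{r\to0}\frac{\mu(B_r(x))}{\pi r^2}$$
exists at every point.

Letting $s\to0$ in (\ref{mono}) shows that
$$\delta^{-2}\int_{B_\delta(x)}\sigma^2\,d\nu\ \le\ e^{\Lambda\delta}\,\delta^{-2}\mu(B_\delta(x))-\pi\Theta(x).$$
The right side is bounded and tends to zero with $\delta$. By dominated convergence,
\begin{equation}\label{tilt}
\lim_{\delta\to0}\ \delta^{-2}\iint_{|x-y|<\delta}\sigma^2\,d\nu(\ell')\,d\mu(x)=0 .
\end{equation}
Similarly, writing the inner integral below in terms of $\mu(B_r(x))$ gives
\begin{equation}\label{Edelta}
E_\delta:=\delta^{-2}\iint e^{-|x-y|^2/8\delta^2}\,d\mu(y)\,d\mu(x)\ \longrightarrow\ 8\pi\int\Theta\,d\mu .
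\end{equation}

\subsection{The heat kernel bound}

\begin{prop}\label{self}
There are constants $c,C>0$ such that, for all small $\delta$,
\begin{equation}\label{main}
[T]^2\ \ge\ c\,\delta^{-4}\iint_{|x-y|<\delta}|\ell-\ell'|^2\,d\nu\,d\nu\ -\ CE_\delta-C\delta^2 .
\end{equation}
Consequently:
\begin{enumerate}
\item[(i)] if $\Theta=0$ $\mu$-almost everywhere, then $[T]^2\ge0$;
\item[(ii)] in all cases, $\delta^{-4}\iint_{|x-y|<\delta}|\ell-\ell'|^2\,d\nu\,d\nu$ stays bounded as $\delta\to0$.
\end{enumerate}
\end{prop}

\pf Identify bivectors with 2-forms, and let $\tau$ be the distributional 2-form on $X$ with $\langle\tau,\phi\rangle_{L^2}=T(\phi)$. Then $*\tau$ is closed and is Poincar\'e dual to $[T]$. The smooth form $e^{-t\Delta/2}{*\tau}$ represents the same class, and $*$ commutes with the Hodge Laplacian $\Delta$. So if $K_t(x,y)$ is the heat kernel on 2-forms,
\begin{equation}\label{heat}
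[T]^2=\langle e^{-t\Delta}\tau,*\tau\rangle=\iint\langle K_t(x,y)\ell',*\ell\rangle\,d\nu\,d\nu
\qquad\mbox{for all } t>0.
\end{equation}

Let $d$ be the Riemannian distance from $x$ to $y$, let $P$ be parallel transport from $y$ to $x$, and let $G_t=(4\pi t)^{-2}e^{-d^2/4t}$. Choose a cutoff $\psi(d)$ that equals 1 near $d=0$ and has small support. The heat kernel expansion \cite[Theorem~2.30]{BGV} is
$$K_t=\psi\,G_t\,(\Phi_0+t\Phi_1+t^2\Phi_2+t^3\Phi_3)+O(t),$$
with smooth $\Phi_j$ and $\Phi_0=(1+O(d^2))P$. Since $(d^2+t)G_t\le Ct^{-1}e^{-d^2/8t}$,
\begin{equation}\label{exp}
|K_t-\psi\,G_tP|\ \le\ Ct^{-1}e^{-d^2/8t}+Ct .
\end{equation}

Now put $\hat\ell=P\ell'$. Both $\ell$ and $\hat\ell$ are simple bivectors, so $\langle\ell,*\ell\rangle=\langle\hat\ell,*\hat\ell\rangle=0$. Therefore
$$\langle\hat\ell,*\ell\rangle=-\tfrac12\big\langle\ell-\hat\ell,\,*(\ell-\hat\ell)\big\rangle=\tfrac12|\ell-\hat\ell|^2-|\ell^+-\hat\ell^+|^2,$$
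where $+$ denotes the self-dual part. The self-dual part of every complex line is $\Omega/2$, where $\Omega=\langle J\cdot,\cdot\rangle$. As $\Omega$ is smooth, $|\ell^+-\hat\ell^+|\le Cd$. Also $|\hat\ell-\ell'|\le Cd$ in $\Lambda^2\R^n$. Hence
$$\langle P\ell',*\ell\rangle\ \ge\ \tfrac14|\ell-\ell'|^2-Cd^2 .$$
Combining this with (\ref{exp}) and $|x-y|\le d$ gives
$$\langle K_t\ell',*\ell\rangle\ \ge\ \tfrac14\,\psi\,G_t\,|\ell-\ell'|^2-Ct^{-1}e^{-|x-y|^2/8t}-Ct .$$
Take $t=\delta^2$. For small $\delta$, the condition $|x-y|<\delta$ implies $d\le2\delta$, and so $\psi G_t\ge c\,\delta^{-4}$. Inserting these bounds in (\ref{heat}) proves (\ref{main}). Statements (i) and (ii) follow from (\ref{Edelta}). \qed

\section{From positive cycles to curves}

This section proves the Positivity Property.

\begin{theorem}\label{pos}
Let $J$ be adapted. If $W$ contains no closed $J$-holomorphic curve, then every positive cycle satisfies $[T]^2\ge0$.
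\end{theorem}

By Proposition~\ref{self}(i), it is enough to produce a closed curve whenever $\mu\{\Theta>0\}>0$. We keep the notation of Section~3 and argue in three steps.

\bigskip
\noindent{\bf Step 1. The smoothed density is nearly constant along $T$.}\ \ Let $k$ be a smooth nonincreasing function on $[0,\infty)$ that is constant near 0, is supported in $[0,1)$, and satisfies $\int_{\R^2}k(|z|)\,dz=1$. Put $k_x(y)=k(|y-x|/\delta)$ and
$$\Theta_\delta(x)=\delta^{-2}\int k_x\,d\mu=\delta^{-2}\int_0^1-k'(s)\,\mu(B_{\delta s}(x))\,ds .$$
These functions are smooth and uniformly bounded, and they converge pointwise to $\Theta$.

\begin{lemma}\label{comm}
$\displaystyle\lim_{\delta\to0}\int\big|\,d\Theta_\delta|_\ell\,\big|\,d\nu(\ell)=0$.
\end{lemma}

\pf Let $v$ be a unit vector in $\ell$, regarded as a constant field on $\R^n$. Then $\partial_v\Theta_\delta(x)=-\delta^{-2}\int\langle\nabla k_x,v\rangle\,d\nu(\ell')$, and
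$$\langle\nabla k_x,v\rangle=\dv_{\ell'}(k_xv)+\langle Q_{\ell'}\nabla k_x,v\rangle .$$
Apply (\ref{fv}) to $V=k_xv$ and use $H(\ell')\perp\ell'$. This gives
$$\partial_v\Theta_\delta(x)=-\delta^{-2}\int\big\langle\,k_xH(\ell')+Q_{\ell'}\nabla k_x\,,\ Q_{\ell'}v\,\big\rangle\,d\nu(\ell').$$
We have $|Q_{\ell'}\nabla k_x|\le C\sigma/\delta$. Because $v\wedge\ell=0$, we also have
$$|Q_{\ell'}v|=|v\wedge\ell'|=|v\wedge(\ell'-\ell)|\le|\ell-\ell'| .$$
Hence
$$\big|\,d\Theta_\delta|_\ell\,\big|\ \le\ C\delta^{-3}\int_{B_\delta(x)}|\ell-\ell'|\,(\sigma+\delta)\,d\nu(\ell').$$
Integrate in $\ell$. By the Cauchy--Schwarz inequality the result is at most
$$C\left(\delta^{-4}\iint_{|x-y|<\delta}|\ell-\ell'|^2\,d\nu\,d\nu\right)^{1/2}
\left(\delta^{-2}\iint_{|x-y|<\delta}(\sigma^2+\delta^2)\,d\nu\,d\nu\right)^{1/2}.$$
The first factor is bounded by Proposition~\ref{self}(ii). The second tends to zero by (\ref{tilt}) and the bound $\mu(B_\delta(x))\le C\delta^2$. \qed

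\medskip
\noindent{\bf Step 2. Reweighting by the density gives a cycle.}

\begin{lemma}\label{renorm}
For every bounded Borel function $f\ge0$ on $\R$, the measure $f(\Theta)\,\nu$ defines a positive cycle.
\end{lemma}

\pf Fix a 1-form $\gamma$, and first let $f$ be any smooth function. Since $T$ vanishes on $d(f(\Theta_\delta)\gamma)$,
$$\int f(\Theta_\delta)\,d\gamma(\ell)\,d\nu=-\int f'(\Theta_\delta)\,(d\Theta_\delta\wedge\gamma)(\ell)\,d\nu .$$
The right side tends to zero by Lemma~\ref{comm}. So $\int f(\Theta)\,d\gamma(\ell)\,d\nu=0$ by dominated convergence. In other words, the push-forward under $\Theta$ of the signed measure $d\gamma(\ell)\,d\nu$ annihilates all smooth functions. This push-forward has compact support, so it is zero, and the identity holds for all bounded Borel $f$. \qed

\medskip
\noindent{\bf Step 3. Extracting a curve.}\ \ We quote two theorems.
\begin{itemize}
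\item {\em Allard's rectifiability theorem} \cite[Theorem~42.4]{Si}. A 2-varifold in $\R^n$ with locally bounded first variation, whose density is positive almost everywhere for its weight measure, is rectifiable. Its multiplicity is its density.
\item {\em The regularity theorem of Rivi\`ere and Tian} \cite{RT}. Suppose $J$ is locally compatible with symplectic forms. Then a compactly supported integer rectifiable 2-cycle whose tangent planes are positively oriented complex lines is a finite sum of closed $J$-holomorphic curves. In dimension four the local hypothesis holds for every $J$ \cite{Le}.
\end{itemize}

Suppose $\mu\{\Theta>0\}>0$, and choose $a>0$ with $\mu\{\Theta>a\}>0$. Let $f(s)=1/s$ for $s>a$ and $f(s)=0$ otherwise. By Lemma~\ref{renorm}, $f(\Theta)\nu$ defines a nonzero positive cycle $S$. By Lemma~\ref{var}, applied to $S$, this measure is a varifold of bounded first variation.

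The Besicovitch differentiation theorem shows that $f(\Theta)\mu$ has density $f(\Theta(x))\,\Theta(x)=1$ at $\mu$-almost every point $x$ of $\{\Theta>a\}$. Allard's theorem therefore identifies $S$ with integration, with multiplicity one, over a rectifiable set whose tangent planes are complex lines with the complex orientation. By the Rivi\`ere--Tian theorem, $S$ is a nonempty sum of closed $J$-holomorphic curves. This proves Theorem~\ref{pos}. \qed

\section{The proof of the Main Theorem}

Part (a) is a special case of the following criterion, in which $b^+$ is arbitrary.

\begin{theorem}\label{crit}
Let $(W,\omega)$ be a minimal weak filling. Suppose that, for some adapted $J$, every nonzero positive cycle has negative self-intersection. Then the conclusions of part (a) of the Main Theorem hold.
\end{theorem}

\pf Choose generic $J_k\to J$ as in Section~2. We claim that some $J_k$ has no nonzero positive cycle.

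Suppose not. Then each $J_k$ has a nonzero positive cycle $T_k$ with $[T_k]^2\ge0$. Indeed, if there is a closed $J_k$-holomorphic curve, let $T_k$ be a simple one. An embedded $J_k$-holomorphic sphere is symplectic, so minimality and Lemma~\ref{generic} give $[T_k]^2\ge0$. If there is no closed curve, any nonzero positive cycle will do, by Theorem~\ref{pos}.

Rescale so that $T_k(\omega)=1$. Using a fixed metric, regard the $T_k$ as measures on the compact bundle of oriented 2-planes of $W$. Their masses are bounded because $\omega$ tames the $J_k$ uniformly. A subsequence converges weakly to a measure carried by the $J$-complex lines. The limit is a positive cycle $T$ for $J$ with $T(\omega)=1$ and $[T]^2=\lim[T_k]^2\ge0$. This contradicts the hypothesis and proves the claim.

For this $J_k$, Lemma~\ref{dual} gives a Liouville form $\lambda$ such that $d\lambda$ tames $J_k$. Each form $(1-s)\omega+s\,d\lambda$ is closed and tames $J_k$. It is therefore symplectic, and it is positive on the complex line $\xi$. Finally, suppose $\omega=d\lambda'$ near $Y$, where $\lambda'|_Y$ is a contact form for $\xi$. Then $(1-s)\lambda'+s\lambda$ also restricts to a contact form for $\xi$, so all of these fillings are strong. \qed

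\medskip
\noindent{\bf Proof of the Main Theorem.}\ \ Lemma~\ref{neg} verifies the hypothesis of Theorem~\ref{crit} for every adapted $J$. This proves (a).

For (b), choose a generic path $J_t$ adapted to $\omega_t$. The forms $\omega_0$ and $\omega_1$ are exact, so $J_0$ and $J_1$ have no closed curves. By Lemmas~\ref{neg} and~\ref{generic}, every simple closed $J_t$-holomorphic curve is an embedded sphere with square $-1$ and $c_1=1$.

Fix a class $A$, and let $I_A$ be the set of $t$ for which such a sphere exists in the class $A$. This set is open, because embedded spheres of square $-1$ are automatically regular \cite[Chapter~2]{W2}. It is also closed. The spheres lie in the compact set $W_0$ and have bounded area, so Gromov compactness applies. A limit is a sum of simple curves with positive multiplicities, each having $c_1=1$. Since $c_1(A)=1$, the limit is a single such sphere. As $0\notin I_A$, the set $I_A$ is empty. Thus no $J_t$ has a closed curve.

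By Theorem~\ref{pos} and Lemma~\ref{neg}, no $J_t$ has a nonzero positive cycle. Let ${\cal L}_t$ be the set of Liouville forms $\lambda$ such that $d\lambda$ tames $J_t$. It is convex, and it is nonempty by Lemma~\ref{dual}. An element of ${\cal L}_t$ belongs to ${\cal L}_{t'}$ for all nearby $t'$. Moreover $\lambda_0\in{\cal L}_0$ and $\lambda_1\in{\cal L}_1$. A partition of unity on $[0,1]$ now gives a smooth path $\lambda_t\in{\cal L}_t$ from $\lambda_0$ to $\lambda_1$. \qed

\medskip
\noindent{\bf Proof of the Corollary.}\ \ Ozsv\'ath and Szab\'o proved that every weak filling of a contact structure on an L-space has $b^+=0$ \cite[Theorem~1.4]{OS}. An L-space is a rational homology sphere, so $[\omega|_Y]=0$ automatically. Blowing down a symplectic $(-1)$-sphere lowers $b_2$ and leaves the boundary unchanged, so finitely many blow-downs make any weak filling minimal. Part (a) then applies. The converse implication is immediate. \qed

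\section{Spin curves as obstructions}

The proof above works because every closed curve of negative square, other than an exceptional sphere, can be perturbed away. A curve of positive square may persist, and the local model of Lee and Parker gives the simplest instance.

\begin{prop}
Let $D$ be a curve of genus $h\ge2$ and let $N$ be a line bundle with $N^2=K_D$. The disk bundle $W\subset N$, which has $b_2=b^+=1$, carries a minimal strong filling that is not joined to a Liouville filling by any path of weak fillings.
\end{prop}

\pf The total space of $N$ has a tautological holomorphic 2-form $\alpha$, given locally by $w\,dw\wedge dz$. Put $\beta={\rm Re}\,\alpha$. This form is symplectic off the zero section $D$. If $Z$ is half the radial vector field, then $\beta=d(\iota_Z\beta)$. Since $Z$ points outward along $Y=\partial W$, the form $\iota_Z\beta$ defines a contact structure $\xi$ on $Y$.

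Near $D$, let $J$ be the structure $J_\alpha$ of \cite[\S1]{LP2}. It agrees with the complex structure along $D$. Its fundamental form is $p\kappa+q\beta$, where $\kappa$ is a K\"ahler form and $p,q$ are positive functions. As $\beta$ is self-dual and orthogonal to $\kappa$, it takes the value $q|\beta|^2/2$ on each complex line. Extend $J$ over $W$ so that $\beta$ tames it off $D$ and $J\xi=\xi$.

Because $\deg N=h-1>0$, we may define $W=\{\rho\le1\}$ by the squared norm $\rho$ of a hermitian metric of positive curvature. For the integrable structure, $dd^c\log\rho=-\pi^*\sigma_D$ off $D$, where $\pi:N\to D$ is the projection and $\sigma_D$ is an area form. Choose a smooth function $\varphi$ with $\varphi(\rho)=\rho$ near 0 and $\varphi(\rho)=\log\rho$ for $\rho\ge1/2$. The closed form
$$\eta=\pi^*\sigma_D+dd^c\varphi(\rho)$$
vanishes near $Y$ and tames $J$ near $D$. So for small $\ep>0$ the form $\omega=\beta+\ep\eta$ tames $J$ everywhere and is a strong filling of $\xi$. It is minimal because its intersection form is positive definite.

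By Lemma~\ref{IL}, every closed $J$-holomorphic curve has image $D$. The curve $D$ has $c_1=1-h$ and index zero. Its normal operator is injective by the Vanishing Theorem of Lee and Parker \cite[Theorem~4.1]{LP2}, so $D$ is regular.

Suppose a path of weak fillings joins $\omega$ to a Liouville filling. Choose a generic path $J_t$ of adapted structures with $J_0=J$. Let ${\cal M}$ be the space of pairs consisting of $t\in[0,1]$ and a $J_t$-holomorphic curve of genus $h$ in the class $[D]$. These curves are simple, since $[D]$ generates $H_2(W)$. So ${\cal M}$ is a 1-manifold with exactly one boundary point at $t=0$ and none at $t=1$.

But ${\cal M}$ is compact. The curves lie in $W_0$, so Gromov compactness applies. A limiting stable map has exactly one nonconstant component, because all such components have positive area and their classes sum to a generator of $H_2(W)$. This component is simple, and if its genus is $g\le h$ then its index is $2(g-h)$. Genericity forces $g=h$, and stability then excludes constant components and nodes. A compact 1-manifold cannot have exactly one boundary point, so no such path exists. \qed

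\medskip
\noindent{\bf Remarks on the hypotheses}

\medskip
\noindent(1) The condition $[\omega|_Y]=0$ is also needed. The product $T^2\times D^2$ is minimal and has $b^+=0$. It weakly fills infinitely many contact structures on $T^3$ \cite{Gi} that have no strong filling \cite{E}. Here the tori $T^2\times\{{\rm pt}\}$ are positive cycles whose class lies in the radical.

\medskip
\noindent(2) With Lemma~\ref{IL}, Theorem~\ref{crit} also applies to some fillings with $b^+>0$. It is enough to have an exact form $\beta\ge0$ that is positive outside a subcomplex whose second homology is negative definite. A minimal K\"ahler filling with strictly pseudoconvex boundary is an example. There one takes $\beta=dd^cu$, with $u$ pulled back from the Remmert reduction, and the subcomplex is the exceptional curve. In this case the conclusion is a weak form of the theorem of \cite{BO}.

\medskip
\noindent(3) ``Liouville'' cannot be replaced by ``Stein'' in the Main Theorem. McDuff's Liouville domains $[0,1]\times M$ \cite{Mc} have $b^+=0$ and disconnected boundary, so they carry no Stein structure.

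{\small
\begin{thebibliography}{TWZZ}
\bibitem[BGV]{BGV} N. Berline, E. Getzler and M. Vergne, {\em Heat kernels and Dirac operators}, Springer, 1992.
\bibitem[BO]{BO} F. Bogomolov and B. de Oliveira, {\em Stein small deformations of strictly pseudoconvex surfaces}, Contemp. Math. {\bf 207} (1997).
\bibitem[Bo]{Bo} J. Bowden, {\em Exactly fillable contact structures without Stein fillings}, Algebr. Geom. Topol. {\bf 12} (2012).
\bibitem[Bu]{Bu} N. Buchdahl, {\em On compact K\"ahler surfaces}, Ann. Inst. Fourier {\bf 49} (1999).
\bibitem[DL]{DL} R. DiPerna and P.-L. Lions, {\em Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. {\bf 98} (1989).
\bibitem[E]{E} Y. Eliashberg, {\em Unique holomorphically fillable contact structure on the 3-torus}, Int. Math. Res. Not. (1996).
\bibitem[El]{El} F. Elkhadhra, {\em Poincar\'e--Lelong formula, $J$-analytic subsets and Lelong numbers of currents on almost complex manifolds}, arXiv:1211.0106.
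\bibitem[Et]{Et} J. Etnyre, {\em Planar open book decompositions and contact structures}, Int. Math. Res. Not. (2004).
\bibitem[G]{G} P. Ghiggini, {\em Strongly fillable contact 3-manifolds without Stein fillings}, Geom. Topol. {\bf 9} (2005).
\bibitem[GGP]{GGP} P. Ghiggini, M. Golla and O. Plamenevskaya, {\em Surface singularities and planar contact structures}, Ann. Inst. Fourier {\bf 70} (2020).
\bibitem[Gi]{Gi} E. Giroux, {\em Une structure de contact, m\^eme tendue, est plus ou moins tordue}, Ann. Sci. \'Ec. Norm. Sup. {\bf 27} (1994).
\bibitem[HL]{HL} R. Harvey and H. B. Lawson, {\em An intrinsic characterization of K\"ahler manifolds}, Invent. Math. {\bf 74} (1983).
\bibitem[La]{La} A. Lamari, {\em Le c\^one k\"ahl\'erien d'une surface}, J. Math. Pures Appl. {\bf 78} (1999).
\bibitem[L]{L} J. Lee, {\em Family Gromov--Witten invariants for K\"ahler surfaces}, Duke Math. J. {\bf 123} (2004).
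\bibitem[LP1]{LP1} J. Lee and T. H. Parker, {\em A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces}, J. Differential Geom. {\bf 77} (2007).
\bibitem[LP2]{LP2} J. Lee and T. H. Parker, {\em An obstruction bundle relating Gromov--Witten invariants of curves and K\"ahler surfaces}, Amer. J. Math. {\bf 134} (2012). Numbering as in the 2009 arXiv version.
\bibitem[Le]{Le} M. Lejmi, {\em Strict nearly K\"ahler 6-manifolds are not compatible with symplectic forms}, C. R. Math. Acad. Sci. Paris {\bf 343} (2006).
\bibitem[LVW]{LVW} S. Lisi, J. Van Horn-Morris and C. Wendl, {\em On symplectic fillings of spinal open book decompositions II}, preprint, 2020.
\bibitem[Mc]{Mc} D. McDuff, {\em Symplectic manifolds with contact type boundaries}, Invent. Math. {\bf 103} (1991).
\bibitem[Mi]{Mi} H. Min, {\em Strongly fillable contact structures without Liouville fillings}, preprint, 2022.
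\bibitem[N]{N} A. N\'emethi, {\em On the Ozsv\'ath--Szab\'o invariant of negative definite plumbed 3-manifolds}, Geom. Topol. {\bf 9} (2005).
\bibitem[NW]{NW} K. Niederkr\"uger and C. Wendl, {\em Weak symplectic fillings and holomorphic curves}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 44} (2011).
\bibitem[O]{O} OpenAI, {\em Taming implies compatibility on four-manifolds}, preprint, 2026, github.com/openai/math.
\bibitem[OS]{OS} P. Ozsv\'ath and Z. Szab\'o, {\em Holomorphic disks and genus bounds}, Geom. Topol. {\bf 8} (2004).
\bibitem[RT]{RT} T. Rivi\`ere and G. Tian, {\em The singular set of 1-1 integral currents}, Ann. of Math. {\bf 169} (2009).
\bibitem[Si]{Si} L. Simon, {\em Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem[Siu]{Siu} Y.-T. Siu, {\em Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. {\bf 27} (1974).
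\bibitem[Su]{Su} D. Sullivan, {\em Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. {\bf 36} (1976).
\bibitem[TWZZ]{TWZZ} Q. Tan, H. Wang, J. Zhou and P. Zhu, {\em On tamed almost complex four manifolds}, arXiv:1712.02948.
\bibitem[W1]{W1} C. Wendl, {\em Strongly fillable contact manifolds and $J$-holomorphic foliations}, Duke Math. J. {\bf 151} (2010).
\bibitem[W2]{W2} C. Wendl, {\em Holomorphic curves in low dimensions}, Lecture Notes in Math. {\bf 2216}, Springer, 2018.
\end{thebibliography}}

\end{document}
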